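\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\B}{\mathbb}
\newcommand{\C}{\mathcal}
\newcommand{\K}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[A Mahler function and products of four linear forms]{On a Mahler function and the failure of the Cassels--Swinnerton-Dyer--Margulis conjecture in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\zeta:=e^{\pi i/6}$, and let $\C{F}(z):=\prod_{n\geqslant 0}(1-(-1)^n\zeta z^{3^n})$; this is the generating function of a $3$--automatic sequence. A conjecture of Cassels and Swinnerton-Dyer, in the form stated by Margulis, says that if $n\geqslant 3$ and a product of $n$ independent real linear forms is bounded away from zero on $\B{Z}^n\setminus\{0\}$, then it is proportional to a form with rational coefficients.

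We show that a two--point Pad\'e table attached to $\C{F}(z)$ is normal, and that its entries take integral values at $z=2-\sqrt3$. From this we deduce that the conjecture is false for $n=4$, with an explicit counterexample built from the numbers $\C{F}(\pm(2-\sqrt3))$. Thus the full diagonal group has a bounded orbit in $\SL_4(\B{R})/\SL_4(\B{Z})$ which is not compact. It also has a compactly supported ergodic invariant measure which is not algebraic.
\end{abstract}

\maketitle

\section{Introduction}

A {\em Mahler function} is a power series $f(z)$ such that $f(z),f(z^k),f(z^{k^2}),\ldots$ are linearly dependent over the rational functions for some $k\geqslant 2$. Mahler \cite{M1929} proved the transcendence of values of many such functions, and their functional equations also give unusually good control of rational approximation. Shallit \cite{S1979} showed that $\sum_{n\geqslant0}b^{-2^n}$ is badly approximable. Following work of Adamczewski and Rivoal \cite{AR2009}, Bugeaud \cite{B2011} proved that the Thue--Morse--Mahler numbers have irrationality exponent $2$, and Coons \cite{C2013} did the same for the sum of the reciprocals of the Fermat numbers. Each of these last three results is a lower bound for a product $|q(q\alpha-p)|$ of two linear forms.

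For three or more forms, the values at integer points have been expected to behave very differently. Let $L_1,\ldots,L_n$ be linearly independent real linear forms in $n$ variables, and suppose that
\begin{equation}\label{adm}
\inf_{\mathbf{x}\in\B{Z}^n\setminus\{0\}}|L_1(\mathbf{x})\cdots L_n(\mathbf{x})|>0.
\end{equation}
Norm forms of totally real number fields have this property. It is conjectured that for $n\geqslant 3$, condition \eqref{adm} forces $L_1\cdots L_n$ to be proportional to a form with rational coefficients. The question was raised for $n=3$ by Cassels and Swinnerton-Dyer \cite{CSD1955} in 1955, and the general statement is given by Margulis \cite{M2000}; see also the survey \cite{L2021}. In its dynamical form, it says that for $n\geqslant3$ every bounded orbit of the group $D$ of positive diagonal matrices of determinant one in $\SL_n(\B{R})/\SL_n(\B{Z})$ is compact. Margulis has also conjectured that for $n\geqslant 3$ every $D$--invariant ergodic probability measure on this space is {\em algebraic}, that is, the invariant measure on a closed orbit of a closed connected group containing $D$; see \cite[Conjecture 1.1]{EKL2006}.

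Lindenstrauss and Weiss \cite{LW2001} proved that an orbit closure which contains a compact orbit is homogeneous. Einsiedler, Katok and Lindenstrauss \cite{EKL2006} proved the conjecture on measures under a hypothesis of positive entropy, and deduced that the bounded orbits form a set of Hausdorff dimension zero transversally to $D$. Irregular orbit closures have been found for proper subgroups of $D$ by Maucourant \cite{Mau2010}, with bounded examples in \cite{I2026}, and for unbounded orbits of $D$ by Shapira \cite{Sh2011}. None of these is a bounded orbit of the full group.

We show that a Mahler function gives a counterexample in dimension four. Set
$$\zeta:=e^{\pi i/6},\qquad \tau:=2-\sqrt3,\qquad \C{F}(z):=\prod_{n\geqslant 0}\left(1-(-1)^n\zeta z^{3^n}\right),$$
and define real linear forms $L_1,\ldots,L_4$ in $\mathbf{x}=(x_0,x_1,x_2,x_3)$ by
\begin{equation}\label{forms}
\begin{aligned}
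L_1(\mathbf{x})+iL_2(\mathbf{x})&:=\C{F}(\tau)\,(x_0+x_1\zeta+x_2\zeta^2+x_3\zeta^3),\\
L_3(\mathbf{x})+iL_4(\mathbf{x})&:=(1+i)\,\C{F}(-\tau)\,(x_0+x_1\zeta^5+x_2\zeta^{10}+x_3\zeta^{15}).
\end{aligned}
\end{equation}

\begin{theorem}\label{main} The forms \eqref{forms} are linearly independent and satisfy
$$\inf_{\mathbf{x}\in\B{Z}^4\setminus\{0\}}|L_1(\mathbf{x})L_2(\mathbf{x})L_3(\mathbf{x})L_4(\mathbf{x})|>0.$$
The form $L_1$ is not proportional to a form with algebraic coefficients. In particular, $L_1L_2L_3L_4$ is not proportional to a form with rational coefficients.
\end{theorem}

\begin{corollary}\label{dyn} There is a bounded $D$--orbit in $\SL_4(\B{R})/\SL_4(\B{Z})$ whose closure contains no compact $D$--orbit. This closure contains uncountably many $D$--orbits, and it supports a $D$--invariant ergodic probability measure which is not algebraic.
\end{corollary}

The construction uses a module of rank two over $\B{Z}[\sqrt3]$, which accounts for the dimension. It does not decide the case $n=3$, or Littlewood's conjecture.

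Our plan comes from \cite{B2011,C2013}: prove that certain Pad\'e approximants to a Mahler function are nondegenerate, and then specialize the variable. Those papers use the Hankel determinants along one diagonal of the Pad\'e table, whereas we need a whole table. The idea of using the whole table of an automatic sequence against a conjecture of this kind is due to Adiceam, Nesharim and Lunnon \cite{ANL2021}, who disproved the $t$--adic Littlewood conjecture over $\B{F}_3$; Lai and Sprang \cite{LS2026} have treated every odd characteristic. Over the real numbers there is an additional difficulty, since the heights of the approximants must be controlled. Along one diagonal this is possible for the series of \cite{S1979}, and for the product $\prod_{n\geqslant0}(1+iz^{2^n})$, whose Hankel determinants were evaluated by Bacher \cite{Ba2006}. For $\C{F}(z)$ it is possible throughout the table, because every approximant takes at $z=i$ a value whose argument is a multiple of $\pi/12$.

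To state this precisely, let $\K:=\B{Q}(\sqrt3)$ and $\LL:=\B{Q}(\zeta)=\K(i)$. Complex conjugation, $\re$ and $\im$ act on series coefficient by coefficient. We write $\ord_0$ and $\ord_\infty$ for the orders of a series in $z$ and in $1/z$, and we set $\C{G}(z):=(1+i)\ol{\C{F}}(1/z)$. Section \ref{Sec2} is devoted to the following result.

\begin{theorem}\label{mainP} Let $a_1,a_2,a_3,a_4$ be integers with sum $1$. There is a nonzero $P\in\LL[z,z^{-1}]$, unique up to a factor in $\K^\times$, such that
\begin{align*}
\ord_0\re(\C{F}P)&\geqslant a_1,& \ord_0\im(\C{F}P)&\geqslant a_2,\\
\ord_\infty\re(\C{G}P)&\geqslant a_3,& \ord_\infty\im(\C{G}P)&\geqslant a_4.
\end{align*}
All four inequalities are equalities. Moreover $P(i)\neq0$, and the argument of $P(i)$ is an integer multiple of $\pi/12$.
\end{theorem}

\noindent In Section \ref{Sec3} we evaluate these approximants at $\tau$ and obtain Theorem \ref{main} and Corollary \ref{dyn}.

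\section{Pad\'e approximants and twelfth roots of unity}\label{Sec2}

Put $\omega:=\zeta^4$ and $r(z):=1-\zeta z$. The functional equation of $\C{G}(z)$ rotates its leading coefficient, so we work with all of the series
$$\C{G}_\eta(z):=\eta\,\ol{\C{F}}(1/z),\qquad \eta\in\C{H}:=\{(1+i)\zeta^k:k\in\B{Z}\}.$$
We have
\begin{equation}\label{FE}
\C{F}(z)=r(z)\,\C{F}(-z^3)\qquad\mbox{and}\qquad \C{G}_{\zeta\eta}(z)=-z^{-1}r(z)\,\C{G}_\eta(-z^3).
\end{equation}
The map $z\mapsto-z^3$ fixes $i$, and it sends the zero $\zeta^{-1}$ of $r(z)$ to $i$.

Given $\eta\in\C{H}$, define four $\K(z)$--linear maps on $\LL(z)$ by
\begin{align*}
\lambda_1(P)&:=\re(\C{F}P),& \lambda_2(P)&:=\im(\C{F}P),\\
\lambda_3(P)&:=\re(\C{G}_\eta P),& \lambda_4(P)&:=\im(\C{G}_\eta P).
\end{align*}
The first two take values in $\K((z))$ and the last two in $\K((1/z))$. Let $o_j(P)$ be $\ord_0\lambda_j(P)$ for $j=1,2$ and $\ord_\infty\lambda_j(P)$ for $j=3,4$, the zero series having order $+\infty$. At a point $(x,y)\in\B{R}^2$ set
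\begin{align*}
v(P)&:=\min\{o_1(P)-x/2,\ o_2(P)+x/2\},\\
w(P)&:=\min\{o_3(P)-y/2,\ o_4(P)+y/2\},
\end{align*}
and $h_P(x,y):=v(P)+w(P)$. For $P\neq0$, the functions $v(P)$ of $x$ and $w(P)$ of $y$ are finite and Lipschitz with constant $1/2$. Both $v$ and $w$ satisfy the ultrametric inequality, and for $A\in\K(z)$ we have
$$v(AP)=\ord_0A+v(P)\qquad\mbox{and}\qquad w(AP)=\ord_\infty A+w(P).$$

By a {\em monomial} we mean $cz^k$ with $c\in\K^\times$ and $k\in\B{Z}$. A nonzero $A\in\K[z,z^{-1}]$ has $\ord_0A+\ord_\infty A\leqslant0$, with equality exactly when it is a monomial.

We use the alternating $\K(z)$--bilinear form $[P,Q]:=\im(\ol{P}Q)$, which is the determinant with respect to the basis $1,i$ of $\LL(z)$. The identities
\begin{equation}\label{det}
\begin{aligned}
\lambda_1(P)\lambda_2(Q)-\lambda_2(P)\lambda_1(Q)&=\C{F}\ol{\C{F}}\,[P,Q],\\
\lambda_3(P)\lambda_4(Q)-\lambda_4(P)\lambda_3(Q)&=\C{G}_\eta\ol{\C{G}_\eta}\,[P,Q]
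\end{aligned}
\end{equation}
show that at every point
\begin{equation}\label{detineq}
v(P)+v(Q)\leqslant\ord_0[P,Q]\qquad\mbox{and}\qquad w(P)+w(Q)\leqslant\ord_\infty[P,Q].
\end{equation}

A point $(m,n)\in\B{Z}^2$ is {\em even} or {\em odd} according to the parity of $m+n$. A {\em square} is a unit square with corners in $\B{Z}^2$, and two odd points are {\em neighbours} if they are the two odd corners of a square. An {\em approximant} at an odd point $p$ is a nonzero $P\in\LL[z,z^{-1}]$ with $h_P(p)\geqslant1/2$.

Finally, let $U$ be the group of those $\rho\in\LL^\times$ whose argument is a multiple of $\pi/12$, and define the character
$$\chi:U\to\{\pm1\},\qquad \chi(\rho):=(\rho/\ol{\rho})^6.$$
Thus $\chi(\rho)=-1$ exactly when the argument of $\rho$ is an odd multiple of $\pi/12$, and in that case $\im\rho\neq0$. The character $\chi$ is trivial on $\K^\times$ and on the powers of $\zeta$, which include $i$, and it equals $-1$ on $\C{H}$.

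We will prove Theorem \ref{mainP} in the following more precise form.

\begin{theorem}\label{table} Let $\eta\in\C{H}$ and let $p=(m,n)$ be an odd point.
\begin{enumerate}
\item[(i)] There is an approximant $P$ at $p$, unique up to a monomial factor.
\item[(ii)] We have $o_1(P)-o_2(P)=m$, $o_3(P)-o_4(P)=n$ and $\sum_{j}o_j(P)=1$. In particular, $h_P(p)=1/2$.
\item[(iii)] We have $P(i)\in U$. If $Q$ is an approximant at a neighbour of $p$, then $[P,Q]\neq0$ and $\chi(Q(i))=-\chi(P(i))$.
\end{enumerate}
\end{theorem}

The proof needs three lemmas. The first is the calculation which dictates our choice of $\C{F}(z)$. For $\rho\in\LL$ and $j\in\B{Z}$, let $\ell_{j,\rho}$ be the unique polynomial in $\K[z]$ of degree at most one with
$$\ell_{j,\rho}(\zeta^{-1})=\zeta^{-j}\rho.$$

\begin{lemma}\label{angle} Let $\rho\in U$ with $\chi(\rho)=-1$, and let $j\in\B{Z}$. Then the number $\Delta:=i^j\rho-\ell_{j,\rho}(i)$ lies in $U$, and
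$$\chi(\Delta)=\begin{cases}-1 & \mbox{if $j\equiv 2\ ({\rm mod}\ 3)$,}\\ \phantom{-}1 & \mbox{if $j\equiv 0,1\ ({\rm mod}\ 3)$.}\end{cases}$$
\end{lemma}

\begin{proof} Every polynomial $\ell$ of degree at most one satisfies
$$\ell(i)=\omega^2\ell(\zeta^{-1})+\sqrt3\,\zeta\,\ell(\zeta),$$
as one checks for $\ell=1$ and $\ell=z$. Since $\ell_{j,\rho}$ has real coefficients and $\zeta^{-1}=i\omega^2$, we get
$$\Delta=i^j(1-\omega^{2j+2})\rho-\sqrt3\,\zeta^{j+1}\ol{\rho}.$$
If $j\equiv2\ ({\rm mod}\ 3)$, the first term vanishes and $\chi(\Delta)=\chi(\ol\rho)=-1$. Otherwise $1-\omega^{2j+2}=\sqrt3\,\zeta^{\pm1}$. Defining the integer $k$ by $2k=2j-1\pm1$, we then have
$$\Delta=\sqrt3\,\zeta^{j+1}(\zeta^{2k}\rho-\ol{\rho})=2\sqrt3\,i\,\zeta^{j+k+1}\im(\zeta^k\rho).$$
The last factor lies in $\K^\times$ because $\chi(\zeta^k\rho)=-1$. Hence $\Delta\in U$ and $\chi(\Delta)=1$.
\end{proof}

\begin{lemma}\label{align} Let $e$ be an even corner of a square, and let $p=e\pm(1,0)$ and $q=e\pm(0,1)$ be its odd corners, the two signs being independent. Let $P$ and $Q$ be approximants at $p$ and $q$ with $[P,Q]\neq0$. Then $h_P(e)=h_Q(e)=0$ and $[P,Q]$ is a monomial. After $Q$ is multiplied by a suitable power of $z$, there is a number $\nu$ such that $\ord_0[P,Q]=2\nu$ and, at the point $e+s(p-e)+t(q-e)$ with $0\leqslant s,t\leqslant1$,
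\begin{equation}\label{vw}
\begin{aligned}
v(P)&=\nu+s/2,&\qquad w(P)&=-\nu-t/2,\\
v(Q)&=\nu-s/2,& w(Q)&=-\nu+t/2.
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof} By the Lipschitz property $h_P(e)\geqslant 0$ and $h_Q(e)\geqslant0$, while \eqref{detineq} gives
$$h_P(e)+h_Q(e)\leqslant\ord_0[P,Q]+\ord_\infty[P,Q]\leqslant0.$$
So equality holds throughout, and in both parts of \eqref{detineq} at $e$. This proves the first assertions. At $e$ the numbers $v(P)$ and $v(Q)$ differ by an integer, so we may arrange that both equal $\nu$. Then $w(P)=w(Q)=-\nu$ at $e$, and $\ord_0[P,Q]=2\nu=-\ord_\infty[P,Q]$.

Since $h_P(p)\geqslant1/2$, we have $v(P)\geqslant\nu+1/2$ when $s=1$, and the Lipschitz property forces $v(P)=\nu+s/2$. Now \eqref{detineq} gives $v(Q)\leqslant\nu-s/2$, and the Lipschitz property gives equality. The formulas for $w$ follow in the same way from $h_Q(q)\geqslant 1/2$.
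\end{proof}

When \eqref{vw} holds, we say that $P$ and $Q$ are {\em aligned at $e$}. We call a square {\em good for $\eta$} if there are approximants $P$ and $Q$ at its two odd corners with
$$[P,Q]\neq0,\qquad P(i),Q(i)\in U,\qquad\mbox{and}\qquad\chi(Q(i))=-\chi(P(i)).$$
Multiplying $P$ or $Q$ by a monomial preserves these conditions.

\begin{lemma}\label{triple} If a square is good for $\eta$, then the nine squares which make up its image under $(x,y)\mapsto(3x,3y)$ are good for $\zeta\eta$.
\end{lemma}

\begin{proof} Take $e,p,q$ as in Lemma \ref{align}, and take $P,Q$ as in the definition of a good square, aligned at $e$. Put $\rho:=Q(i)/P(i)$, so that $\chi(\rho)=-1$, and put
$$P^*(z):=\frac{P(-z^3)}{r(z)},\qquad Q^*(z):=\frac{Q(-z^3)}{r(z)}.$$
Clearly $[P^*,Q^*]\neq0$. For $P^*$, $Q^*$ and their combinations we use the parameter $\zeta\eta$. By \eqref{FE},
\begin{equation}\label{pull}
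\lambda_j(P^*)=\begin{cases}\lambda_j(P)(-z^3) & \mbox{if $j=1,2$,}\\ -z^{-1}\lambda_j(P)(-z^3) & \mbox{if $j=3,4$,}\end{cases}
\end{equation}
and likewise for $Q^*$. Write the points of the large square as $3e+s(p-e)+t(q-e)$ with $0\leqslant s,t\leqslant3$. By \eqref{vw} and \eqref{pull}, for $A,B\in\K[z,z^{-1}]$ we have there
\begin{align*}
v(AP^*)&=3\nu+\ord_0A+s/2,& w(AP^*)&=1-3\nu+\ord_\infty A-t/2,\\
v(BQ^*)&=3\nu+\ord_0B-s/2,& w(BQ^*)&=1-3\nu+\ord_\infty B+t/2.
\end{align*}

The large square contains eight odd points, namely those with $s+t$ odd. At each of them we define $S:=AP^*+BQ^*$ by the table below. In the last two columns, which are computed from the preceding formulas, we write
$$v_*:=\min\{v(AP^*),v(BQ^*)\}\quad\mbox{and}\quad w_*:=\min\{w(AP^*),w(BQ^*)\}.$$
\begin{equation}\label{eight}
\renewcommand{\arraystretch}{1.15}
\begin{array}{c|c|c|c|c}
(s,t) & A & B & v_*-3\nu & w_*+3\nu\\ \hline
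(1,0) & -\ell_{1,\rho} & z & 1/2 & 0\\
(2,1) & -\ell_{2,\rho} & z^2 & 1 & -1/2\\
(3,2) & -\ell_{3,\rho} & z^3 & 3/2 & -1\\
(0,1) & 1 & -\ell_{0,1/\rho} & 0 & 1/2\\
(1,2) & z^{-1} & -\ell_{-1,1/\rho} & -1/2 & 1\\
(2,3) & z^{-2} & -\ell_{-2,1/\rho} & -1 & 3/2\\
(3,0) & r\ol{r} & 0 & 3/2 & -1\\
(0,3) & 0 & r\ol{r} & 0 & 1/2
\end{array}
\end{equation}
Here $r\ol r=1-\sqrt3z+z^2$. In every row
$$A(\zeta^{-1})P(i)+B(\zeta^{-1})Q(i)=0,$$
so $S$ has no pole at $\zeta^{-1}$ and is a nonzero Laurent polynomial. In every row we also have $v_*+w_*=1/2$. Thus $S$ is an approximant at the corresponding point.

Next, we have
$$S(i)=\frac{A(i)P(i)+B(i)Q(i)}{r(i)},\qquad r(i)=\sqrt3\,\zeta^{-1},\qquad (r\ol r)(i)=-\sqrt3\,i.$$
We apply Lemma \ref{angle} to $\rho$ in the first three rows and to $1/\rho$ in the next three. It follows that $S(i)\in U$ in all eight rows, and that the values of $\chi(S(i))/\chi(P(i))$, from top to bottom, are
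$$1,\ -1,\ 1,\ -1,\ 1,\ -1,\ 1,\ -1.$$
That is, $\chi(S(i))=(-1)^t\chi(P(i))$. So if $S$ and $S'=A'P^*+B'Q^*$ belong to neighbouring points, then $\chi(S'(i))=-\chi(S(i))$.

It remains to show that $[S,S']\neq0$ for such a pair, or equivalently that $AB'-A'B\neq0$. Within the large square, the only neighbour of $(3,0)$ is $(2,1)$ and the only neighbour of $(0,3)$ is $(1,2)$; in these cases the claim is visible in the table. In the other cases, each of $(A,B)$ and $(A',B')$ has an entry which is a unit of $\K[z,z^{-1}]$. If the two pairs were proportional, both the factor and its inverse would lie in $\K[z,z^{-1}]$. Then $S'/S$ would be a monomial and $\chi(S'(i))=\chi(S(i))$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{table}] Since $\C{F}(0)=1$ and $\C{G}_\eta(\infty)=\eta$, the constants $i$, $1$, $i/\eta$ and $1/\eta$ are approximants at $(1,0)$, $(-1,0)$, $(0,1)$ and $(0,-1)$, respectively. As $\chi(\eta)=-1$, the four squares in $[-1,1]^2$ are good for every $\eta\in\C{H}$. By Lemma \ref{triple} and induction, so are the squares in $[-3^k,3^k]^2$ for all $k\geqslant0$. Hence every square is good for every $\eta\in\C{H}$.

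Choose a square with corner $p$, with approximants $P$ at $p$ and $Q$ at the other odd corner as in the definition of a good square. By Lemma \ref{align}, $h_P(p)=1/2$ and $[P,Q]$ is a monomial. If $P'$ is any approximant at $p$, then $h_P(p)+h_{P'}(p)>0$, so $[P,P']=0$ by \eqref{detineq}. Thus $P'=AP$ with $A=[P',Q]/[P,Q]\in\K[z,z^{-1}]$. From $h_{P'}(p)\geqslant h_P(p)$ we get $\ord_0A+\ord_\infty A\geqslant0$, so $A$ is a monomial. This proves (i), and (iii) follows.

We may now use the same $P$ in all four squares with corner $p$. By Lemma \ref{align}, $h_P$ vanishes at the four points $p\pm(1,0)$ and $p\pm(0,1)$. So $v(P)$ drops by $1/2$ when $x$ moves from $m$ to either of $m\pm1$, and this requires $o_1(P)-m/2=o_2(P)+m/2$. Similarly $o_3(P)-n/2=o_4(P)+n/2$. Then $\sum_jo_j(P)=2h_P(p)=1$, which proves (ii).
\end{proof}

For an even point $e=(x,y)$ and $\nu\in x/2+\B{Z}$, define the $\K$--vector space
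$$E(e,\nu):=\{S\in\LL[z,z^{-1}]:\ v(S)\geqslant\nu\mbox{ and }w(S)\geqslant-\nu\mbox{ at }e\}.$$
Note that $E(e,\nu+1)=zE(e,\nu)$. An approximant at any of the four points $e\pm(1,0)$, $e\pm(0,1)$ has $v+w=0$ at $e$, so it lies in $E(e,\nu)$ after multiplication by a power of $z$.

\begin{corollary}\label{eval} The map $S\mapsto S(i)$ is a $\K$--linear isomorphism from $E(e,\nu)$ onto $\LL$.
\end{corollary}

\begin{proof} Take approximants $P,Q\in E(e,\nu)$ which are aligned at $e$. Any $S\in E(e,\nu)$ equals $AP+BQ$ with $A=[S,Q]/[P,Q]$ and $B=[P,S]/[P,Q]$. By Lemma \ref{align} and \eqref{detineq}, these are Laurent polynomials with no pole at $0$ or $\infty$, hence constants. So $P,Q$ is a basis of $E(e,\nu)$. By Theorem \ref{table}(iii), $Q(i)/P(i)$ is not real, so $P(i),Q(i)$ is a basis of $\LL$ over $\K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainP}] Take $\eta=1+i$ and the odd point $p=(a_1-a_2,a_3-a_4)$. Any nonzero solution of the four inequalities is an approximant at $p$, and equality holds in each because $\sum_jo_j(P)=1$. Conversely, an approximant at $p$ can be multiplied by exactly one power of $z$ so as to have $o_1(P)=a_1$, and then $o_j(P)=a_j$ for all $j$ by Theorem \ref{table}(ii). The remaining assertions follow from parts (i) and (iii) of that theorem.
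\end{proof}

\section{Products of linear forms from values of $\C{F}(z)$}\label{Sec3}

Let $\C{O}:=\B{Z}[\zeta]$. This ring is a free $\B{Z}[\sqrt3]$--module with basis $1,\zeta$, and
\begin{equation}\label{half}
2[\alpha,\beta]\in\B{Z}[\sqrt3]\qquad\mbox{for all }\alpha,\beta\in\C{O}.
\end{equation}
Let $\sigma$ be the automorphism of $\LL$ with $\sigma\zeta=\zeta^5$. It fixes $i$, commutes with complex conjugation, and sends $\sqrt3$ to $-\sqrt3$ and $\tau$ to $1/\tau$. We write $f^\sigma$ for the result of applying $\sigma$ to the coefficients of $f$. All constants implied by $\ll$, $\asymp$ and $O(\cdot)$ in this section are absolute.

The number $1+\zeta$ has argument $\pi/12$, and it is a unit because $|1+\zeta|^2=2+\sqrt3$. So the finite set
$$\C{N}:=\{\zeta^k,\ \zeta^k(1+\zeta):k\in\B{Z}\}$$
consists of units of $\C{O}$, and $U=\K^\times\C{N}$. We call an approximant $P$ {\em normalized} if $P(i)\in\C{N}$. By Theorem \ref{table} there is a normalized approximant at each odd point, and it is unique up to a factor $\pm z^k$.

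We begin with integrality, which rests on the congruence
\begin{equation}\label{cong}
\tau-i=2(1-\zeta)\in2\C{O}.
\end{equation}

\begin{lemma}\label{integral} If $P$ and $Q$ are normalized approximants at neighbouring points, then $P(\tau)$ and $Q(\tau)$ lie in $\C{O}$, and $[P(\tau),Q(\tau)]$ is the product of $[P(i),Q(i)]$ and a unit of $\B{Z}[\sqrt3]$.
\end{lemma}

\begin{proof} By Corollary \ref{eval}, each space $E(e,\nu)$ determines a $\K$--linear map $\Gamma:\LL\to\LL$ by the rule $\Gamma(S(i))=S(\tau)$ for $S\in E(e,\nu)$. We claim that $\Gamma(\C{O})=\C{O}$. Since $i$ and $\tau$ are units, the truth of the claim does not depend on $\nu$. For $e=(0,0)$ and $\nu=0$, the space consists of the constants and $\Gamma$ is the identity. So it is enough to pass from an even corner $e$ of a square to the opposite corner $e'$.

Let $P,Q\in E(e,\nu)$ be normalized approximants for this square, aligned at $e$, and put $\alpha:=P(i)$ and $\beta:=Q(i)$. By \eqref{vw} with $s=t=1$, both $P$ and $zQ$ lie in $E(e',\nu+1/2)$. The map attached to this space is therefore $\Gamma\circ g$, where $g$ is the $\K$--linear bijection of $\LL$ given by
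$$g(a\alpha+bi\beta)=a\alpha+b\tau\beta\qquad(a,b\in\K).$$
We must show that $g(\C{O})=\C{O}$.

Let $u\in U$ be a unit of $\C{O}$ with $\chi(u)=-1$. Then $2i\im u=\ol u\,(u/\ol u-1)$, and $u/\ol u-1$ divides $(u/\ol u)^6-1=-2$. So $2\im u$ divides $2$ in $\B{Z}[\sqrt3]$. This applies to $u=i\ol\alpha\beta$ and to $u=\ol\alpha\beta$. Now for $\xi=a\alpha+bi\beta$ we have
$$2[\alpha,\xi]=b\cdot2\im(i\ol\alpha\beta)\qquad\mbox{and}\qquad2[\alpha,g(\xi)]=b\tau\cdot2\im(\ol\alpha\beta).$$
By \eqref{half}, if either $\xi$ or $g(\xi)$ lies in $\C{O}$, then $2b\in\B{Z}[\sqrt3]$. In that case $g(\xi)-\xi=b(\tau-i)\beta$ lies in $\C{O}$ by \eqref{cong}, and so both $\xi$ and $g(\xi)$ do. This proves the claim.

It follows that the determinant of $\Gamma$ over $\K$ is a unit of $\B{Z}[\sqrt3]$, and the lemma is proved for pairs $P,Q$ which lie in a common space $E(e,\nu)$. With the notation above, this covers both $P,Q$ and $P,zQ$. The assertion is unaffected if both members of a pair are multiplied by $z$, or if one is multiplied by $-1$ or by $z^2$. Hence it holds for all normalized pairs.
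\end{proof}

We turn to the size of the remainders. For a normalized approximant $P$ at $p$, with parameter $\eta$, write
$$\lambda_j(P)=\begin{cases}c_j(P)\,z^{o_j(P)}f_{j,P}(z) & \mbox{if $j=1,2$,}\\ c_j(P)\,z^{-o_j(P)}f_{j,P}(1/z) & \mbox{if $j=3,4$,}\end{cases}$$
where $c_j(P)\in\K^\times$ and $f_{j,P}\in1+z\K[[z]]$. The series $f_{j,P}$, and the number $c_j(P)$ up to sign, depend only on $j$, $p$ and $\eta$.

\begin{lemma}\label{ratio} There is a finite subset of $\K^\times$ which contains $c_j(P)/c_j(Q)$ for all $j$, all $\eta$, and all normalized approximants $P$ and $Q$ at neighbouring points.
\end{lemma}

\begin{proof} Let $j=1$. In the square determined by the two points, let $e=(x,y)$ be the even corner with the larger first coordinate, and let $R$ be a normalized approximant at $e+(1,0)$. We may suppose that $P$, $Q$ and $R$ lie in $E(e,\nu)$, and then each has $v=\nu$ at $e$. For $S\in E(e,\nu)$, let $\phi(S)$ be the coefficient of $z^{\nu+x/2}$ in $\lambda_1(S)$.

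By Theorem \ref{table}(ii), we have $o_1-o_2\leqslant x$ for $P$ and $Q$, and $o_1-o_2>x$ for $R$. Hence $o_1(P)=o_1(Q)=\nu+x/2<o_1(R)$, and so
$$\phi(P)=c_1(P),\qquad \phi(Q)=c_1(Q),\qquad \phi(R)=0.$$
By Corollary \ref{eval}, the linear functional $\phi$ is a nonzero multiple of $S\mapsto[R(i),S(i)]$. Thus
$$\frac{c_1(P)}{c_1(Q)}=\frac{[R(i),P(i)]}{[R(i),Q(i)]},$$
and $P(i),Q(i),R(i)$ lie in the finite set $\C{N}$. For $j=2$, use the even corner $e$ with the smaller first coordinate and the point $e-(1,0)$. For $j=3,4$, argue in the same way with the second coordinate.
\end{proof}

\begin{lemma}\label{size} Let $P$ be a normalized approximant at $p$, and let $\|p\|$ be the maximum norm of $p$. For each $j$,
\begin{enumerate}
\item[(i)] $\log|c_j(P)|$ and $\log|\sigma c_j(P)|$ are $O(\log(2+\|p\|))$,
\item[(ii)] $f_{j,P}$ and $f_{j,P}^\sigma$ converge in the unit disc, and their values at $\tau$ are $O(1)$.
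\end{enumerate}
\end{lemma}

\begin{proof} Every odd point $p'$ lies in the image of some square under multiplication by $3$, and every element of $\C{H}$ has the form $\zeta\eta$ with $\eta\in\C{H}$. Carry out the construction of Lemma \ref{triple} for this square, with $P$ and $Q$ normalized. There are finitely many possibilities for $P(i)$ and $Q(i)$, and hence for the table \eqref{eight} and the values $S(i)$. After rescaling, we obtain a normalized approximant
$$S=AP^*+BQ^*$$
at $p'$, where $A$ and $B$ belong to a fixed finite subset of $\K[z,z^{-1}]$.

When $p'=3p$ we have $B=0$, so by \eqref{pull} the ratio $c_j(S)/c_j(P)$ lies in a fixed finite set. Any odd point of the large square is joined to $3p$ by at most three steps between neighbours. So Lemma \ref{ratio} shows that in all cases
\begin{equation}\label{finite}
c_j(S)/c_j(P)\ \mbox{ and }\ c_j(S)/c_j(Q)\ \mbox{ lie in a fixed finite subset of }\K^\times.
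\end{equation}
Since $\|p\|\leqslant\|p'\|/3+1$, repeating this step $O(\log(2+\|p'\|))$ times leads from $p'$ to a point of norm at most $2$. This proves (i).

At $p'$ we have $v(S)\geqslant v_*$ and $w(S)\geqslant w_*$, while $v(S)+w(S)=1/2=v_*+w_*$. Hence $v(S)=v_*$ and $w(S)=w_*$. By Theorem \ref{table}(ii), the two terms in the minimum defining $v(S)$ are equal at $p'$, and the same is true of $w(S)$. It follows that
$$o_j(AP^*)\geqslant o_j(S)\quad\mbox{and}\quad o_j(BQ^*)\geqslant o_j(S)\qquad(1\leqslant j\leqslant4).$$
Divide the identity $\lambda_j(S)=\lambda_j(AP^*)+\lambda_j(BQ^*)$ by the leading term of its left side, and replace $z$ by $1/z$ if $j=3,4$. Using \eqref{pull}, we get
$$f_{j,S}(z)=A_j(z)f_{j,P}(-z^3)+B_j(z)f_{j,Q}(-z^3).$$
By the inequalities just proved, the Laurent polynomials $A_j$ and $B_j$ contain no negative powers of $z$. They have boundedly many terms, and by \eqref{finite} their coefficients lie in a fixed finite subset of $\K$.

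Let $b_k$ be the supremum of the absolute values of the coefficients of $1,z,\ldots,z^k$ in all of the series $f_{j,P}$ and $f_{j,P}^\sigma$, for all $j$, $p$ and $\eta$. Then $b_0=1$, and the last identity gives $b_k\leqslant Cb_{\lfloor k/3\rfloor}$ for $k\geqslant1$, with an absolute constant $C\geqslant1$. So $b_k\leqslant C^{1+\log_3k}$ for $k\geqslant 1$. This bound is polynomial in $k$, which proves (ii).
\end{proof}

From now on $\eta=1+i$. We identify $\mathbf{x}\in\B{Z}^4$ with $\xi=\sum_kx_k\zeta^k\in\C{O}$, so that \eqref{forms} reads
$$L_1(\xi)+iL_2(\xi)=\C{F}(\tau)\,\xi,\qquad L_3(\xi)+iL_4(\xi)=(1+i)\,\C{F}(-\tau)\,\sigma\xi.$$
The next lemma supplies two independent approximations at every scale.

\begin{lemma}\label{boxes} Let $M_1,\ldots,M_4$ be positive real numbers. There are positive real numbers $X_1,\ldots,X_4$ with
$$X_1X_2X_3X_4\ll1,\qquad \frac{X_1}{X_2}\asymp\frac{M_1}{M_2},\qquad\frac{X_3}{X_4}\asymp\frac{M_3}{M_4},$$
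and there are $\alpha_1,\alpha_2\in\C{O}$, linearly independent over $\K$, with $|L_j(\alpha_k)|\ll X_j$ for all $j$ and $k$.
\end{lemma}

\begin{proof} Let $p$ be an odd point, to be chosen below. Take normalized approximants $P$ at $p$ and $Q$ at a neighbour of $p$, aligned at an even corner of their square. Put $\alpha_1:=P(\tau)$ and $\alpha_2:=Q(\tau)$. By Lemma \ref{integral} these numbers lie in $\C{O}$ and are linearly independent over $\K$. Set
$$X_j:=\begin{cases}|c_j(P)|\,\tau^{o_j(P)} & \mbox{if $j=1,2$,}\\ |\sigma c_j(P)|\,\tau^{o_j(P)} & \mbox{if $j=3,4$.}\end{cases}$$

Since $\tau$ is real, $L_j(\alpha_1)=\lambda_j(P)(\tau)$ for $j=1,2$. Since $\sigma(\zeta^{-1})=-\zeta$, we have $\C{G}^\sigma(1/\tau)=(1+i)\C{F}(-\tau)$. Also $\sigma\alpha_1=P^\sigma(1/\tau)$, and so $L_j(\alpha_1)=\lambda_j(P)^\sigma(1/\tau)$ for $j=3,4$. Thus Lemma \ref{size}(ii) gives $|L_j(\alpha_1)|\ll X_j$ for all $j$. By alignment and Theorem \ref{table}(ii) we have $|o_j(P)-o_j(Q)|\leqslant1$. So the same argument, together with Lemma \ref{ratio}, gives $|L_j(\alpha_2)|\ll X_j$.

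By Lemma \ref{align} we can write $[P,Q]=\kappa z^k$ with $\kappa\in\K^\times$. In each line of \eqref{det} the two products on the left have different orders, by Theorem \ref{table}(ii). Comparing leading coefficients and using Lemma \ref{ratio}, we find that
$$|\kappa|\asymp|c_1(P)c_2(P)|\qquad\mbox{and}\qquad|\sigma\kappa|\asymp|\sigma c_3(P)\,\sigma c_4(P)|.$$
On the other hand $\kappa\tau^k=[P(\tau),Q(\tau)]$, so Lemma \ref{integral} shows that $|\kappa\,\sigma\kappa|$ takes only finitely many values. As $\sum_jo_j(P)=1$, we conclude that $X_1X_2X_3X_4\asymp\tau|\kappa\,\sigma\kappa|\ll1$.

It remains to choose $p$. By Theorem \ref{table}(ii),
$$\frac{1}{\log\tau}\left(\log\frac{X_1}{X_2},\ \log\frac{X_3}{X_4}\right)=p+\delta(p),$$
where
$$\delta(p):=\frac{1}{\log\tau}\left(\log\left|\frac{c_1(P)}{c_2(P)}\right|,\ \log\left|\frac{\sigma c_3(P)}{\sigma c_4(P)}\right|\right).$$
So it suffices to find, for any given $u\in\B{R}^2$, an odd point $p$ with $p+\delta(p)=u+O(1)$. The odd points are the vertices of a tilted square grid whose edges join neighbours. Extend $\delta$ to a continuous map $\B{R}^2\to\B{R}^2$ by bilinear interpolation on the cells of this grid. By Lemma \ref{ratio}, $\delta$ varies by $O(1)$ on each cell, and by Lemma \ref{size}(i), $\delta(\mathbf{y})=O(\log(2+\|\mathbf{y}\|))$. Hence the map $\mathbf{y}\mapsto u-\delta(\mathbf{y})$ sends a sufficiently large closed disc about the origin into itself, and it has a fixed point by Brouwer's theorem. Any vertex $p$ of a cell containing this fixed point satisfies $p+\delta(p)=u+O(1)$.
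\end{proof}

Besides these lemmas we need two known results. The first is a special case of Mahler's theorem; see \cite[Theorem 1.2]{N1996}.

\begin{lemma}[Mahler \cite{M1929}]\label{Mahler} Let $f(z)$ be a power series with coefficients in a number field, which converges in the unit disc and is transcendental over $\B{C}(z)$. Suppose that $f(z)=b(z)f(z^d)$, where $d\geqslant2$ and $b(z)$ is a polynomial with algebraic coefficients. If $\alpha$ is algebraic, $0<|\alpha|<1$, and $b(\alpha^{d^k})\neq0$ for all $k\geqslant0$, then $f(\alpha)$ is transcendental.
\end{lemma}

\begin{lemma}[Lindenstrauss and Weiss \cite{LW2001}]\label{LW} Let $n\geqslant3$. If the closure of a $D$--orbit in $\SL_n(\B{R})/\SL_n(\B{Z})$ contains a compact $D$--orbit, then this closure is an orbit of a closed subgroup containing $D$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}] The map $\xi\mapsto(\xi,\sigma\xi)$ embeds $\C{O}$ as a lattice in $\B{C}^2$, and $\C{F}(\pm\tau)\neq0$. So the four forms are linearly independent.

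Let $\xi\in\C{O}$ be nonzero, take any numbers $M_j>|L_j(\xi)|$, and apply Lemma \ref{boxes}. For at least one $\alpha\in\{\alpha_1,\alpha_2\}$ the number $d:=2[\xi,\alpha]$ is nonzero. It lies in $\B{Z}[\sqrt3]$ by \eqref{half}, so $|d\,\sigma d|\geqslant1$. Now
\begin{align*}
\tfrac12|\C{F}(\tau)|^2\,d&=L_1(\xi)L_2(\alpha)-L_2(\xi)L_1(\alpha),\\
|\C{F}(-\tau)|^2\,\sigma d&=L_3(\xi)L_4(\alpha)-L_4(\xi)L_3(\alpha).
\end{align*}
Since $M_1X_2\asymp M_2X_1$ and $M_3X_4\asymp M_4X_3$, this gives
$$|d|\ll(M_1M_2X_1X_2)^{1/2}\qquad\mbox{and}\qquad|\sigma d|\ll(M_3M_4X_3X_4)^{1/2}.$$
Multiplying these and using $X_1X_2X_3X_4\ll1$, we obtain $M_1M_2M_3M_4\gg1$. Letting each $M_j$ decrease to $|L_j(\xi)|$, we have
$$|L_1(\xi)L_2(\xi)L_3(\xi)L_4(\xi)|\gg1,$$
as required.

We have $L_1(1)=\re\C{F}(\tau)$ and $L_1(i)=-\im\C{F}(\tau)$. If $L_1$ were proportional to a form with algebraic coefficients, then $\ol{\C{F}}(\tau)/\C{F}(\tau)$ would be algebraic. To exclude this, let $\C{C}(z):=\prod_{n\geqslant0}(1+\omega z^{3^n})$. We claim that
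\begin{equation}\label{cantor}
\ol{\C{F}}(z)/\C{F}(z)=(1+iz)\,\C{C}(z^2).
\end{equation}
Indeed, the factorizations
$$1-iz^3=(1+iz)\,r(z)\,(1-\zeta^5z)\qquad\mbox{and}\qquad1+\omega z^2=\ol r(z)\,(1-\zeta^5z)$$
show, with \eqref{FE}, that both sides of \eqref{cantor} satisfy $r(z)f(z)=\ol r(z)f(-z^3)$. This equation has only one power series solution with constant term $1$.

The coefficient of $z^n$ in $\C{C}(z)$ is a power of $\omega$ if the ternary expansion of $n$ has no digit $2$, and is zero otherwise. This sequence has infinitely many nonzero terms and arbitrarily long runs of zeros, so it is not eventually periodic. Since it takes finitely many values, Szeg\H{o}'s theorem \cite{Sz1922} shows that the unit circle is a natural boundary of $\C{C}(z)$. In particular $\C{C}(z)$ is transcendental over $\B{C}(z)$. As $\C{C}(z)=(1+\omega z)\C{C}(z^3)$, Lemma \ref{Mahler} shows that $\C{C}(\tau^2)$ is transcendental, and by \eqref{cantor} so is $\ol{\C{F}}(\tau)/\C{F}(\tau)$.

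Finally, every linear factor of a nonzero form with rational coefficients is proportional to a form with algebraic coefficients. So $L_1L_2L_3L_4$ is not proportional to a rational form.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dyn}] Let $\Lambda$ be the image of $\B{Z}^4$ under $(L_1,L_2,L_3,L_4)$, scaled to have covolume one. The group $D$ preserves the product of the coordinates. So by Theorem \ref{main}, the nonzero vectors of the lattices in $D\Lambda$ are bounded away from zero. By Mahler's compactness criterion, the closure $Y$ of $D\Lambda$ is compact.

The orbit $D\Lambda$ is not compact. Otherwise the stabilizer of $\Lambda$ would be cocompact in $D$, and would contain a matrix with distinct diagonal entries. Then $L_1$ would be a left eigenvector, with a simple eigenvalue, of an integer matrix. It would thus be proportional to a form with algebraic coefficients, contrary to Theorem \ref{main}.

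Next we note that if a closed subgroup $H\supseteq D$ of $\SL_4(\B{R})$ has a bounded orbit, then its identity component is $D$. If not, the Lie algebra of $H$, being normalized by $D$, contains an elementary matrix $E_{jk}$ with $j\neq k$. Every lattice has a vector with nonzero $k$th coordinate. A suitable $\exp(sE_{jk})$ makes the $j$th coordinate of this vector vanish, and then $D$ makes the vector arbitrarily short. So every orbit of $H$ is unbounded.

Suppose that $Y$ contains a compact $D$--orbit. By Lemma \ref{LW}, $Y$ is an orbit of a closed subgroup $H\supseteq D$, and we have just seen that $D$ is open in $H$. So the $D$--orbits in $Y$ are open in $Y$, and therefore also closed. This makes $D\Lambda$ compact, a contradiction.

Let $Y_0$ be a minimal nonempty closed $D$--invariant subset of $Y$. If $Y_0$ were a countable union of orbits, then by Baire's theorem one of these $\sigma$--compact sets would have an interior point, and hence be open in $Y_0$. By minimality it would equal $Y_0$ and be compact, which we have excluded.

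Finally, since $D$ is abelian and $Y$ is compact, $Y$ supports a $D$--invariant ergodic probability measure. If this measure were algebraic, its support would be a closed orbit in $Y$ of a closed connected group $H\supseteq D$. Then $H=D$, and $Y$ would again contain a compact $D$--orbit.
\end{proof}

\begin{thebibliography}{CSD}

\bibitem[ANL]{ANL2021}
F.~Adiceam, E.~Nesharim, and F.~Lunnon, \emph{On the $t$-adic Littlewood conjecture}, Duke Math. J. \textbf{170} (2021), 2371--2419.

\bibitem[AR]{AR2009}
B.~Adamczewski and T.~Rivoal, \emph{Irrationality measures for some automatic real numbers}, Math. Proc. Cambridge Philos. Soc. \textbf{147} (2009), 659--678.

\bibitem[Bac]{Ba2006}
R.~Bacher, \emph{La suite de Thue--Morse et la cat\'egorie Rec}, C. R. Math. Acad. Sci. Paris \textbf{342} (2006), 161--164.

\bibitem[Bug]{B2011}
Y.~Bugeaud, \emph{On the rational approximation to the Thue--Morse--Mahler numbers}, Ann. Inst. Fourier (Grenoble) \textbf{61} (2011), 2065--2076.

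\bibitem[Coo]{C2013}
M.~Coons, \emph{On the rational approximation of the sum of the reciprocals of the Fermat numbers}, Ramanujan J. \textbf{30} (2013), 39--65.

\bibitem[CSD]{CSD1955}
J.~W.~S. Cassels and H.~P.~F. Swinnerton-Dyer, \emph{On the product of three homogeneous linear forms and indefinite ternary quadratic forms}, Philos. Trans. Roy. Soc. London Ser. A \textbf{248} (1955), 73--96.

\bibitem[EKL]{EKL2006}
M.~Einsiedler, A.~Katok, and E.~Lindenstrauss, \emph{Invariant measures and the set of exceptions to Littlewood's conjecture}, Ann. of Math. (2) \textbf{164} (2006), 513--560.

\bibitem[Inh]{I2026}
\emph{Inhomogeneous bounded orbits of diagonal groups}, preprint, arXiv:2612.46066.

\bibitem[Lin]{L2021}
E.~Lindenstrauss, \emph{Recent progress on rigidity properties of higher rank diagonalizable actions and applications}, arXiv:2101.11114.

\bibitem[LS]{LS2026}
L.~Lai and J.~Sprang, \emph{On the $P(t)$-adic Littlewood conjecture in odd characteristics}, preprint, arXiv:2606.00633.

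\bibitem[LW]{LW2001}
E.~Lindenstrauss and B.~Weiss, \emph{On sets invariant under the action of the diagonal group}, Ergodic Theory Dynam. Systems \textbf{21} (2001), 1481--1500.

\bibitem[Mah]{M1929}
K.~Mahler, \emph{Arithmetische Eigenschaften der L\"osungen einer Klasse von Funktionalgleichungen}, Math. Ann. \textbf{101} (1929), 342--366.

\bibitem[Mar]{M2000}
G.~A. Margulis, \emph{Problems and conjectures in rigidity theory}, Mathematics: frontiers and perspectives, Amer. Math. Soc., Providence, RI, 2000, pp.~161--174.

\bibitem[Mau]{Mau2010}
F.~Maucourant, \emph{A nonhomogeneous orbit closure of a diagonal subgroup}, Ann. of Math. (2) \textbf{171} (2010), 557--570.

\bibitem[Nis]{N1996}
Ku.~Nishioka, \emph{Mahler functions and transcendence}, Lecture Notes in Mathematics, vol.~1631, Springer-Verlag, Berlin, 1996.

\bibitem[Shal]{S1979}
J.~Shallit, \emph{Simple continued fractions for some irrational numbers}, J. Number Theory \textbf{11} (1979), 209--217.

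\bibitem[Shap]{Sh2011}
U.~Shapira, \emph{A solution to a problem of Cassels and Diophantine properties of cubic numbers}, Ann. of Math. (2) \textbf{173} (2011), 543--557.

\bibitem[Sze]{Sz1922}
G.~Szeg\H{o}, \emph{\"Uber Potenzreihen mit endlich vielen verschiedenen Koeffizienten}, Sitzungsber. Preuss. Akad. Wiss. Phys.-Math. Kl. (1922), 88--91.

\end{thebibliography}

\end{document}
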